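\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry,tikz-cd}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\ocM}{\overline{\mathcal M}}
\newcommand{\oM}{\overline M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\bA}{\mathbb A}
\newcommand{\bG}{\mathbb G}
\newcommand{\bK}{\mathbb K}
\newcommand{\fL}{\mathfrak L}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\sat}{\mathrm{sat}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\ST}{\overline{\mathrm{ST}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}
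\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ord}{ord}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title{The Hassett--Keel program for pointed curves of genus four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ascher, DeVleming, Liu and Wang completed the Hassett--Keel program for $\oM_4$. We extend their modularity and wall crossing results to any number $n$ of marked points. For $\alpha>3/8$, every log canonical model of $\oM_{4,n}$ in the big range is the good moduli space of a smooth stack of curves with planar singularities. This covers the whole program when $n\le2$. The bound is optimal: for every $n\ge3$, the wall at $\alpha=3/8$ cannot be crossed by a stack of Gorenstein curves with ample log canonical bundle. The main tool is a construction of Gorenstein models from lattices of holomorphic differentials.
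\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The \emph{Hassett--Keel program} predicts that the log canonical models of the moduli space of stable curves are again moduli spaces of curves. In the formulation of \cite{AFSvdW}, which allows marked points, one considers for rational $\alpha\in[0,1]$ the divisor
\[
\fL_\alpha=K_{\ocM_{g,n}}+\alpha\delta+(1-\alpha)\psi=(2-\alpha)(\kappa-t\lambda),
\qquad t=\frac{11-12\alpha}{2-\alpha},
\]
where $\kappa=12\lambda-\delta+\psi$, and the model
\[
\oM_{g,n}(\alpha)=\Proj\bigoplus_{m\ge0}H^0\big(\ocM_{g,n},\lfloor m\fL_\alpha\rfloor\big).
\]
The problem is to realize $\oM_{g,n}(\alpha)$, whenever $\fL_\alpha$ is big, as the good moduli space of a stack of pointed curves.

For arbitrary $g$ and $n$, this has been done for $\alpha>\frac23-\epsilon$ \cite{HH09,HH13,AFSvdW,AFS17a,AFS17b}. Tasin and Viviani \cite{TV} compare the resulting stacks with $\Theta$-semistable loci. Gori, Modin and Pernice \cite{GMP} construct moduli spaces of curves with $A_{\le5}$ singularities, which are proper but not projective for $g\ge3$.

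In genus four without marked points, the program was completed by Ascher, DeVleming, Liu and Wang \cite{ADLW}, building on \cite{Fed12,CMJL14}. The models are good moduli spaces of stacks of lci curves, related by wall crossings down to the terminal value $\frac8{17}$. With one marked point, Jensen \cite{Jen13} constructed birational contractions of $\oM_{4,1}$ by GIT.

In this paper we determine exactly how far the theorem of \cite{ADLW} extends to pointed curves.

\begin{thm}\label{thm:main}
Let $n\ge1$, and let $I_n$ be the set of rational $\alpha\in(\frac38,1]$ for which $\fL_\alpha$ is big on $\ocM_{4,n}$.
\begin{enumerate}
\item For each $\alpha\in I_n$, the $\alpha$-semistable curves of Definition \ref{def:ss} form an open substack $\ocM_{4,n}(\alpha)$ of the stack of all pointed curves. It is smooth, of finite type, and has affine diagonal. Its curves have planar singularities and ample log canonical bundle, and its good moduli space is the projective variety $\oM_{4,n}(\alpha)$.
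\item The stack $\ocM_{4,n}(\alpha)$ equals $\ocM_{4,n}$ for $\alpha>\frac9{11}$, and changes at only finitely many critical values. Each critical value $\alpha_c\in I_n$ gives a diagram
\[
\begin{tikzcd}
\ocM_{4,n}(\alpha_c+\epsilon)\arrow[r,hook]\arrow[d]&\ocM_{4,n}(\alpha_c)\arrow[d]&\ocM_{4,n}(\alpha_c-\epsilon)\arrow[l,hook']\arrow[d]\\
\oM_{4,n}(\alpha_c+\epsilon)\arrow[r]&\oM_{4,n}(\alpha_c)&\oM_{4,n}(\alpha_c-\epsilon)\arrow[l]
\end{tikzcd}
\]
with open immersions above and projective birational morphisms below.
\item At each such $\alpha_c$, some $\alpha_c$-semistable curve has a $\bG_m$-action whose weights on $\lambda$ and $\kappa$ satisfy $\chi_\lambda\ne0$ and $\chi_\kappa=t(\alpha_c)\chi_\lambda$.
\end{enumerate}
\end{thm}

Part (3) says that the critical values arise as predicted in \cite{AFS16}. Our second result shows that the bound $\frac38$ is sharp whenever it is reached.

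\begin{thm}\label{thm:sharp}\leavevmode
\begin{enumerate}
\item For $n=1$ the divisor $\fL_\alpha$ is big if and only if $\alpha>\frac{30}{67}$, and for $n=2$ if and only if $\alpha>\frac38$. Thus Theorem \ref{thm:main} covers the whole Hassett--Keel program of $\oM_{4,1}$ and $\oM_{4,2}$.
\item For $n\ge3$ the divisor $\fL_{3/8}$ is big. There is no finite type open substack $\cX$ of the stack of pointed Gorenstein curves with ample log canonical bundle such that $\cX$ contains $\ocM_{4,n}(\frac38+\epsilon)$ and the natural map $\ocM_{4,n}(\frac38+\epsilon)\to\oM_{4,n}(\frac38)$ extends to a good moduli space morphism on $\cX$.
\end{enumerate}
Consequently, the whole program for $\oM_{4,n}$ is a sequence of wall crossings of such curves if and only if $n\le2$.
\end{thm}

\begin{table}[htbp]\renewcommand{\arraystretch}{1.3}
\caption{The Hassett--Keel program for $\oM_{4,n}$}
\begin{tabular}{|c|l|l|l|}
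\hline
$n$&\textbf{$\fL_\alpha$ is big}&\textbf{Gorenstein wall crossing}&\textbf{Reference}\\ \hline\hline
$0$&iff $\alpha>8/17$&throughout&\cite{ADLW}\\
$1$&iff $\alpha>30/67$&throughout&Theorems \ref{thm:main}, \ref{thm:sharp}\\
$2$&iff $\alpha>3/8$&throughout&Theorems \ref{thm:main}, \ref{thm:sharp}\\
$\ge3$&for all $\alpha\ge3/8$&for $\alpha>3/8$, not at $3/8$&Theorems \ref{thm:main}, \ref{thm:sharp}\\
\hline
\end{tabular}
\end{table}

\begin{rem}[Scope]
Unlike \cite{ADLW}, we do not list the critical values: our proof treats all of them at once. For $n\ge3$ we make no claim about $\alpha<\frac38$, or about moduli of non-Gorenstein curves. The case $n=0$ is quoted from \cite{ADLW} and is not used in the proofs.
\end{rem}

\subsection{Method of proof}
We work in a smooth stack $\cU$ of curves with planar singularities, in which $\ocM_{4,n}$ has complement of codimension at least two. Sections of multiples of $\fL_\alpha$ extend to $\cU$, and $\ocM_{4,n}(\alpha)$ is the union of their nonvanishing loci. The difficulty is to show that $\cU$ contains enough curves.

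Let $C$ be a smooth pointed curve over a valued field. A model of $C$ gives lattices in its spaces of differentials, and hence local degrees of $\kappa$ and $\lambda$. We consider more generally any system of lattices for which all tensors defined on $\ocM_{4,n}$ are integral. We show that it can be replaced by a model in $\cU$ without increasing either $\kappa$ or $\kappa-4\lambda$ (Sections \ref{sec:models} and \ref{sec:bounded}). Since
\begin{equation}\label{eq:convex}
\kappa-t\lambda=\tfrac t4(\kappa-4\lambda)+\big(1-\tfrac t4\big)\kappa,
\end{equation}
a system which minimizes $\kappa-t\lambda$ for some $0<t<4$ must itself come from a model. The inequality $t<4$ is equivalent to $\alpha>\frac38$. In Section \ref{sec:gms} we turn this valuative statement into the existence of good moduli spaces.

\subsection{Gorenstein models from lattices}
Twisting the dualizing sheaf by a piecewise linear function is an established way to contract subcurves to Gorenstein singularities; see \cite{Boz,BB,CC}, and \cite{NW} for a description by residues. We attach such a function to a whole lattice of differentials, and cut out a possibly nonnormal model by a trace condition. The only obstruction is a cubic form. If it is not integral, the quadrics through the limiting canonical curve cut out a surface, and we use this surface to shrink the lattice. This step is in the spirit of the slope inequalities of Xiao and Konno \cite{Xiao,Konno}.

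\section{Preliminaries}

We work over an algebraically closed field $\Bbbk$ of characteristic zero and fix $n\ge1$. We use freely that $\kappa$ is ample, that the classes $\psi_i$ are nef and big, and that the Hodge bundle is nef on moduli of stable pointed curves \cite{ACG,Kol90}.

\subsection{Stacks of curves}

\begin{defn}
An \emph{allowable curve} is a projective, locally planar, possibly nonreduced curve $X$, with a divisor $\Sigma=p_1+\dots+p_n$ of distinct smooth points, such that $h^0(\cO_X)=1$, $h^1(\cO_X)=4$, the bundle $L_X=\omega_X(\Sigma)$ is ample, and no nonzero section of $\omega_X$ vanishes on $X_\red$.
\end{defn}

Gluing local embeddings over two affine open sets exhibits $X$ as a divisor on a smooth formal surface $S$, where we compute intersection numbers. Put $X^\flat=X-X_\red$.

\begin{lem}\label{lem:multiple}
Let $X$ be allowable.
\begin{enumerate}
\item If $0<B\le X^\flat$, then $H^1(\cO_B)=0$ and $(X-B)\cdot B=\deg L_X|_B+2\chi(\cO_B)\ge3$. In particular, multiple components are smooth and rational.
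\item Let $Z=X$, or $Z=X-2Y$ for a component $Y$ of multiplicity two. Then $H^0(Z,F^{-1})=0$ for every ample line bundle $F$.
\item A component $Y$ of multiplicity at least three has $Y^2\ge0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) A section of $\omega_B$ is a section of $\omega_X$ vanishing on $X-B\ge X_\red$, so it is zero. The formula is adjunction, as $B$ carries no marked points.

(2) A nonzero section of $F^{-1}$ vanishes on $Z_\red$. Let $Z-B$ be the largest divisor on which it vanishes. Then $F^{-1}(B-Z)|_B$ has a generically nonvanishing section, so $(Z-B)\cdot B<0$. For $Z=X$ this contradicts (1). For $Z=X-2Y$ we have $B+Y\le X^\flat$, so $\chi(\cO_{B+Y})\ge1$, that is, $B\cdot Y\le\chi(\cO_B)$. Again (1) gives $(Z-B)\cdot B>0$.

(3) We have
\[
\deg L_X|_{X^\flat}+\chi(\cO_{X^\flat})=\chi(\omega_X)-\chi(\omega_{X_\red})\le4 .
\]
So $X^\flat$ is $2Y$, $3Y$ or $2Y+Y'$, with components of degree one. The left side is then $4-Y^2$, $6-3Y^2$ or $6-Y^2-2Y\cdot Y'$ respectively, and $Y\cdot Y'\le1$ by (1).
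\end{proof}

By \cite[Theorem 1.1]{CFHR} and its proof, a line bundle of degree at least $2p_a(B)+1$ on every subcurve $B$ is very ample and has vanishing $H^1$. Thus $L_X^9$ is very ample. By Lemma \ref{lem:multiple}(2), $H^1(L_X^m)=0$ for $m\ge2$; this also holds for $m=1$, because $n\ge1$. The last condition in the definition says that $\eta^{6+n}\ne0$ for all nonzero $\eta\in H^0(\omega_X)$, so it is open. Hence allowable curves form an open substack of finite type of the stack of all pointed curves.

Let $\cU$ be its largest open substack which is smooth and in which the complement of $\ocM_{4,n}$ has codimension at least two.

\begin{prop}\label{prop:U}
An allowable curve whose multiple components all satisfy $Y^2\ge0$ lies in $\cU$.
\end{prop}

\begin{proof}
The sheaf $\mathcal T^1_X$ surjects onto $\mathcal N=\cO_S(X)|_{X^\flat}$ with kernel of finite length. For $0<B\le X^\flat$ we have
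\[
\deg\mathcal N|_B-(2p_a(B)-2)=(X-B)\cdot B-K_S\cdot B\ge3 .
\]
So $\mathcal N$ is very ample and the obstruction space $H^1(\mathcal T^1_X)$ vanishes. Moreover, first order deformations of $X$ surject onto $H^0(\mathcal N)$.

Reduced locally planar curves which are not nodal occur in codimension at least two. Suppose that nonreduced curves occur along a locus of codimension at most one in the versal space of $X$. The limit of their multiple components contains a component $Y$ of $X$, of multiplicity $e\ge2$. Slicing the versal family at two general points of $Y$ gives Weierstrass polynomials $y^e+\sum_{j<e}a_{ij}y^j$, $i=1,2$, whose discriminants both vanish on this locus. Since $\mathcal N$ separates points, $a_{10}$ and $a_{20}$ are part of a coordinate system. The initial forms of the discriminants are multiples of $a_{10}^{e-1}$ and $a_{20}^{e-1}$, so the discriminants have no common factor. This is a contradiction.
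\end{proof}

Let $\cH$ and $\cV_m$ be the bundles on $\cU$ with fibers $H^0(\omega_X)$ and $H^0(L_X^m)$. Up to torsion,
\begin{equation}\label{eq:mumford}
\det\cH=\lambda,\qquad\det\cV_m=\lambda+\tbinom m2\kappa .
\end{equation}
A \emph{covariant} is a section over $\ocM_{4,n}$ of a tensor product of these bundles and their duals. Every covariant extends to $\cU$.

\begin{defn}\label{def:ss}
A curve in $\cU$ is \emph{$\alpha$-semistable} if some section of a positive multiple of $\fL_\alpha$ does not vanish at it. We write $\ocM_{4,n}(\alpha)$ for the open substack of such curves.
\end{defn}

Fix $j\gg0$, and let $P\to\cU$ be the bundle of frames of $\cH,\cV_1,\dots,\cV_j$. Then $\cU=[P/G]$, where $G$ is a product of general linear groups and $P$ is a smooth variety. The multiplication maps, the residues at the marked points and the inclusion $\cH\subset\cV_1$ determine a framed curve. They give an injective morphism from $P$ to an affine space, so $P$ is quasi-affine.

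\subsection{Good moduli spaces}\label{sec:prelimgms}
For a DVR $R$ with uniformizer $\varpi$, let
\[
\ST_R=[\Spec R[a,b]/(ab-\varpi)\,/\,\bG_m],
\]
with weights $1,-1$. A stack is \emph{S-complete} if maps from $\ST_R\setminus0$ extend uniquely to $\ST_R$. Let $\cX$ be of finite type with affine diagonal. We use the following results.
\begin{enumerate}
\item[(G1)] If $\cX$ is S-complete, its closed points have reductive stabilizers \cite{AHLH}.
\item[(G2)] A closed point $y$ with reductive stabilizer $G_y$ has an affine \'etale neighborhood $([\Spec A/G_y],w)\to(\cX,y)$ inducing an isomorphism of stabilizers at $w$. If $\cX$ has good moduli space $\Spec\Bbbk$, then $\cX$ is itself of this form \cite{AHR}.
\item[(G3)] If $R$ is complete, compatible maps to $\cX$ from the infinitesimal neighborhoods of the closed point of $\ST_R$ come from a unique map $\ST_R\to\cX$ \cite{AHR}.
\end{enumerate}

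\subsection{Lattices and norms}\label{sec:norms}
All valued fields are real valued extensions of the trivially valued field $\Bbbk$. After enlarging such a field $\bK$, we may and do assume that it is algebraically closed and spherically complete with value group $\mathbb R$. Let $R$ be its valuation ring, $\fm$ the maximal ideal and $k=R/\fm$. A \emph{lattice} is a finite free $R$-submodule spanning a $\bK$-vector space, or equivalently the unit ball of a norm. Degrees of lattices satisfy $\deg(g\Lambda)=\deg\Lambda+\log|\det g|$.

Let $(C,\Sigma)$ be a smooth $n$-pointed curve of genus four over $\bK$. Put $H=H^0(\omega_C)$ and $V_m=H^0(L_C^m)$. We normalize degrees to be zero on the lattices of the stable model.

A nodal model $\cY$ of $(C,\Sigma)$ has a skeleton in $C^{\rm an}$, with a vertex for each component, an edge for each node, and a leg for each marked point. Its complement is a union of open discs, apart from the marked points. We write $\|\theta\|$ for the K\"ahler norm of $\theta\in V_m$, a function on the points of type $2$ \cite{Tem,BN}. At a vertex of $\cY$ it is the norm defined by $\omega_\cY(\Sigma)^m$, and on a disc or annulus with coordinate $z$ one has $\|dz\|=\rho$ at the point of radius $\rho$. The function $\log\|\theta\|$ is convex on edges and nonincreasing along legs, and has slope at most $-m$ in directions leading away from the skeleton. Since $\operatorname{char}k=0$, the norm is preserved by finite covers.

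\section{Gorenstein models from lattices of differentials}\label{sec:models}

For a lattice $N\subset H$, put $d_N=\max_{\eta\in N}\log\|\eta\|$ and $D=\max(d_N,0)$. Define
\[
N^\sat=\{\eta\in H:\log\|\eta\|\le D\},\qquad
A_m=\{\theta\in V_m:\log\|\theta\|\le(m-1)D\},
\]
\[
B_m=B_m(N)=N^m+A_m,\qquad\gamma(N)=\deg B_2-5\deg N .
\]
Here $N^m$ is the image of $\Sym^mN$ in $V_m$. The lattice $N^\sat$ contains both $N$ and the stable lattice, and has the same function $D$. We call $N$ \emph{saturated} if $N=N^\sat$. The aim of this section is the following theorem.

\begin{thm}\label{thm:model}
For every lattice $N\subset H$, there are a saturated lattice $N'\subset N^\sat$ with $\gamma(N')\le\gamma(N)$ and a model $X\in\cU(R)$ of $(C,\Sigma)$ such that $H^0(\omega_X)=N'$ and $H^0(L_X^m)=B_m(N')$ for all $m\ge1$.
\end{thm}

\subsection{The nodal model of a lattice}

\begin{lem}\label{lem:nodal}
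There is a nodal model $\cY$ of $(C,\Sigma)$ on which $D$ defines an effective vertical Cartier divisor, with support $Y_+$ disjoint from $\Sigma$, such that $L=\omega_\cY(\Sigma+D)$ has the following properties.
\begin{enumerate}
\item $N$ generates $L$ along $Y_+$, and $L$ has positive degree on all other components.
\item $H^0(L(-\Sigma))=N^\sat$ and $H^0(\omega_\cY(\Sigma)\otimes L^{m-1})=A_m$.
\item $d_N\ge0$ on the part of the skeleton of $\cY$ outside the stable skeleton.
\end{enumerate}
\end{lem}

\begin{proof}
Start with a nodal model on which $N$ generates a line bundle. Then $d_N$ is affine with integer slopes on the edges, and tends to $-\infty$ along the legs. Subdivide so that $d_N$ does not change sign on any edge and is negative at the marked components. Now $D$ is Cartier, and $N$ generates $L$ along $Y_+$.

Consider a component outside $Y_+$, whose normalization has genus $h$ and $e$ special points. The degree of $L$ on it is $2h-2+e+\sum s_i$, where the $s_i\ge0$ are the outgoing slopes of $D$. If this is not positive, then $h=0$, and either $e=2$ and $s_1=s_2=0$, or $e=1$ and $s_1\le1$. Contract the component. The divisor $D$ remains Cartier. If the image point lies on $Y_+$, then $s_1=1$ and the old $L$ is the pullback of the new one, so $N$ still generates. Repeating gives (1).

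If a point $y$ is at distance $r$ from its retraction $y_0$ to the skeleton, then $D(y)\ge D(y_0)-r$. This is clear if $D(y_0)=0$, and follows from (1) otherwise. By Section \ref{sec:norms}, the inequalities defining $N^\sat$ and $A_m$ can therefore be tested at the vertices, which proves (2).

Outside the stable skeleton, the skeleton consists of trees, on which $d_N$ decreases towards the leaves. By (1), each leaf is a component lying in $Y_+$ or meeting $Y_+$. So $d_N\ge0$ there, proving (3).
\end{proof}

\begin{lem}\label{lem:nodes}
Let $\widetilde Y$ be the partial normalization of $\cY_0$ at a set of nodes. The values at these nodes of elements of $A_2=H^0(\omega_\cY(\Sigma)\otimes L)$ are subject only to the residue conditions imposed by the connected components of $\widetilde Y$ on which $L$ has degree zero.
\end{lem}

\begin{proof}
Since $L$ is nef, $H^1(\omega_{\cY_0}(\Sigma)\otimes L)=0$, so sections lift from $\cY_0$. The cokernel of evaluation is dual to $H^0(\widetilde Y,L^{-1}(-\Sigma))$.
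\end{proof}

\subsection{The trace construction}
Assume that $N$ is saturated. Enlarge $\Sigma$ to $\Sigma^+$ by adding two general sections through each component outside $Y_+$, and put $L^+=\omega_\cY(\Sigma^++D)$. Comparing residues, we can write
\begin{equation}\label{eq:split}
N^+:=H^0(L^+)=N\oplus N_1,\qquad N_1\subset H^0(\omega_\cY(\Sigma^+)).
\end{equation}
In the same way $H^0(L)=N+A_1$. The bundle $L^+$ is generated by $N$ along $Y_+$, and by $H^0(\omega_\cY(\Sigma^+))$ on the rest of $\cY_0$.

A pair $\xi=(\xi_0,\xi_1)$ in $N^+$ generating $L^+$ defines a map $p\colon\cY\to\bP^1_R$. The trace on the generic fiber gives a cubic form
\[
\tau_\xi\colon\Sym^3N\longrightarrow H^0(C,\omega_C\otimes p^*\cO(2))\xrightarrow{\ \Tr\ }H^0(\bP^1_\bK,\omega(2))=\bK .
\]

\begin{prop}\label{prop:trace}
Suppose that $\tau_\xi$ takes values in $R$ for some $\xi$. Then there is a morphism $\pi\colon\cY\to X$ to a Gorenstein model of $(C,\Sigma)$ with the following properties.
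\begin{enumerate}
\item $L_X$ is ample, $\pi^*L_X=L$, and $h^0(\cO_{X_0})=1$.
\item $H^0(\omega_X)=N$ and $H^0(L_X^m)=B_m$ for $m\ge1$.
\item $\fa=\pi_*\cO_\cY(-D)$ is an ideal of $\cO_X$. Its zero set has preimage $Y_+$, and $\pi$ is an isomorphism elsewhere. The local rings of $\cO_X/\fa$ are localizations of algebras generated by ratios of elements of $N$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $X'\to\bP^1_R$ be the Stein factorization of $p$. It is finite and flat, and $X'_0$ is reduced and connected. The map $\cY\to X'$ contracts the components of degree zero. These lie in $Y_+$, so $L$ descends. We regard sheaves on $X'$ as sheaves on $\bP^1_R$. We have ideals
\[
\fa=p_*\cO_\cY(-D)\ \subset\ \fc=\omega_{X'}(\Sigma)\otimes L^{-1}\ \subset\ \cO_{X'},
\]
and $\fc/\fa$ is supported at the images of the contracted components. Define
\[
T\colon\cO_{X'}\to H^\vee\otimes\omega_{\bP^1},\qquad T(h)(\eta)=\Tr(h\eta),\qquad M=T^{-1}(N^\vee\otimes\omega_{\bP^1_R}).
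\]

We first compute $M$. The bundle $\mathcal E=L(-\Sigma)$ satisfies $H^0(\mathcal E(-1))=H^0(\cO(-\Sigma^+))=0$ on both fibers. So on each fiber it is a sum of line bundles of nonpositive degree. Since $N=H^0(\mathcal E)$, the bundle $N\otimes\cO$ is a direct summand on each fiber. By duality, $T$ maps $\fc$ onto $N^\vee\otimes\omega_{\bP^1_R}$, and this map is surjective on global sections after twisting by $\cO(m)$ with $m\ge1$.

Next let $W$ be the cokernel of the Koszul map $\cO(-2)\to N^+\otimes\cO(-1)$. It is the sum of $\cO$ and copies of $\cO(-1)$. The natural map $W\to\cO_{X'}$ is the inclusion of a subbundle, because $h^0(\cO_{X'_0})=1$. Its corank is $(6+|\Sigma^+|)-(2+|\Sigma^+|)=4$, and $T(W)=0$ for degree reasons. Hence $W=\ker T$. Using \eqref{eq:split}, we obtain
\begin{equation}\label{eq:M}
0\to W\to M\to N^\vee\otimes\cO(-2)\to0,\qquad M=W+\fc=N\cdot\cO(-1)+\fc .
\end{equation}

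As $\fc$ is an ideal, $M$ is a subring as soon as $N^2\cdot\cO(-2)\subset M$. This is the hypothesis on $\tau_\xi$. Put $X=\Spec M$. By \eqref{eq:M}, $X$ is flat and $h^0(\cO_{X_0})=1$. It agrees with $X'$ away from the zero set of $\fc$. Dualizing \eqref{eq:M} gives $H^0(\omega_X)=N$. It also gives $\omega_X=N\cdot\cO+\omega_{X'}$, since $W$ is a subbundle of $\cO_{X'}$. Therefore
\[
\omega_X(\Sigma^+)=N\cdot\cO+\omega_{X'}(\Sigma^+)=M(1).
\]
So $X$ is Gorenstein, and (1) holds.

Since $H^1(\omega_\cY(\Sigma))=0$, the module $H^0(\fc L)\subset N+A_1$ surjects onto $(\fc/\fa)\otimes L$. Moreover $N$ generates $L$ on the support of this sheaf. It follows that $H^0(\fc L^m)\subset B_m$ and, with \eqref{eq:split} and \eqref{eq:M}, that (3) holds.

Finally, a section of $M(m)$ is the sum of a section of $W(m)$ and a section of $\fc(m)$. By \eqref{eq:split} it lies in $N^m+H^0(\fc(m))$. If it has no poles along $\Sigma^+-\Sigma$, then neither has the second summand. Thus $H^0(L_X^m)\subset N^m+H^0(\fc L^m)\subset B_m$, and the reverse inclusion is clear.
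\end{proof}

\subsection{Minimal lattices}
The module $B_2(N^\sat)/B_2(N)$ is a quotient of $\Sym^2N^\sat/\Sym^2N$. Since $N$ has rank four, the latter has length $5(\deg N^\sat-\deg N)$. Therefore
\begin{equation}\label{eq:sat}
\gamma(N^\sat)\le\gamma(N).
\end{equation}
Call a saturated lattice $N$ \emph{minimal} if there is no saturated $N'\subsetneq N$ with $\gamma(N')\le\gamma(N)$. We write $\bar N=N/\fm N$ and $\bar B_2=B_2/\fm B_2$. For a submodule of $A_2$, a bar denotes its image in $\bar B_2$.

\begin{lem}\label{lem:shrink}
Let $N$ be minimal. Let $E\subset\bar N$ be a subspace of codimension $r\ge1$ whose common zero set $\cZ$ in $Y_+$ is nonempty. Let $A^E\subset A_2$ consist of the sections of $\omega_\cY(\Sigma)\otimes L$ which vanish at every node and on every component of $\cY_0$ contained in $\cZ$. Then the subspaces
\[
F_1=E\bar N+\bar A_2,\qquad F_2=E^2+\bar A^E
\]
of $\bar B_2$ satisfy $\codim F_1+\codim F_2<5r$.
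\end{lem}

\begin{proof}
Lift $E$ to a direct summand $N_0\subset N$. Put $N'=N_0+\varpi N$, where $|\varpi|=e^{-\epsilon}$ and $\epsilon>0$ is small, and use primes for the objects attached to $N'$.

At a fixed point of $C^{\rm an}$ which specializes into $\cZ$ and has $D>0$, the elements of $N_0$ have norm less than $e^D$. So $D'=D-\epsilon$ there. In particular $(N')^\sat\subsetneq N$.

The submodule $A^E$ is cut out modulo $\fm$ by finitely many functionals $A_2\to R$. These are the constant Laurent coefficients on the annuli of the nodes in $\cZ$, and the values at sections through general points of the components in $\cZ$. By the previous paragraph, they all map $A_2'$ into $\varpi R$.

Now $B_2'=N_0^2+\varpi N_0N+\varpi^2N^2+A_2'$. Choose a basis of $B_2^\vee$ whose reduction is adapted to $F_1^\perp\subset F_2^\perp$. For small $\epsilon$, the basis elements reducing into $F_1^\perp$ map $B_2'$ into $\varpi^2R$, and those reducing into $F_2^\perp$ map it into $\varpi R$. Hence
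\[
\gamma(N)-\gamma(N')\ge\epsilon(\codim F_1+\codim F_2-5r).
\]
The left side is negative, by \eqref{eq:sat} and minimality.
\end{proof}

\begin{prop}\label{prop:integral}
If $N$ is minimal, then $\tau_\xi$ takes values in $R$ for some $\xi$.
\end{prop}

\begin{proof}
Suppose not. Then $Y_+$ has a component of positive degree, since otherwise $\fc=\cO_{X'}$ in the construction above. Let $J$ be the kernel of $\Sym^2\bar N\to\bar B_2/\bar A_2$, a system of quadrics in $\bP^3_k$. It contains the reduction $\bar q\ne0$ of a quadric through the canonical image of $C$, and $\bar q$ maps to zero in $\bar B_2$. The morphism $Y_+\to\bP^3_k$ given by $\bar N$ has image in $V(J)$.

We claim that $V(J)$ contains a surface. Take $\xi$ general, and choose $\rho\in\fm$ so that $\rho\tau_\xi$ is integral with nonzero reduction $\bar\tau$. The trace $\Tr(\theta\eta)$ is integral for $\eta\in N$ and $\theta\in A_2+N_1N$. So $\bar\tau$ kills $J\cdot\bar N$. Also $\Tr(\xi_i\eta\eta')=0$ for $\eta,\eta'\in N$, because $H^0(\omega_{\bP^1}(1))=0$. Thus $\bar\tau$ kills all multiples of the $N$-components of $\xi_0$ and $\xi_1$ in \eqref{eq:split}. These two linear forms define a general line in $\bP^3_k$. The restriction of $J$ to this line does not generate all binary cubics, so it has a common zero. This proves the claim.

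Choose an irreducible surface $Q\subset V(J)$. Either $Q$ is a plane $b=0$, or it is the quadric $\bar q=0$, in which case we put $b=0$. Restriction gives a surjection $\bar B_2\to H^0(\cO_Q(2))$ with kernel $\mathcal K=b\bar N+\bar A_2$. We choose a component $Z$ of $\cY_0$ and a point $z\in Z\cap Y_+$ mapping to $Q$, as follows.
\begin{itemize}
\item If a component of $Y_+$ of positive degree does not map into $Q$, call it $Z$. Then $Q$ is a plane, and we let $z$ be a zero of $b$ on $Z$.
\item Otherwise, take a simple path in the dual graph from a component of $Y_+$ of positive degree to a marked component. Let $z$ be the first node at which it leaves $Y_+$, and $Z$ the next component.
\end{itemize}
Let $E\subset\bar N$ be the hyperplane of sections vanishing at $z$. The images of $F_1$ and $F_2$ in $H^0(\cO_Q(2))$ have codimension at least $1$ and $3$, and $F_2\cap\mathcal K=bE+\bar A^E$.

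Restrict elements of $\mathcal K$ to sections of $L^2$ on a branch of $Z$ at $z$. In the first case $\bar A_2$ restricts to zero, and $b$ does not. In the second case, Lemma \ref{lem:nodes} gives an element of $A_2$ which is nonzero at $z$ as a section of $\omega_\cY(\Sigma)\otimes L$. In both cases the least order of vanishing of an element of $\mathcal K$ is finite, and every element of $bE+\bar A^E$ vanishes to higher order. Hence $F_2\cap\mathcal K\ne\mathcal K$, and $\codim F_2\ge4$. This contradicts Lemma \ref{lem:shrink}.
\end{proof}

\begin{prop}\label{prop:planar}
If $N$ is minimal, the model $X$ of Proposition \ref{prop:trace} lies in $\cU(R)$.
\end{prop}

\begin{proof}
We first show that $X_0$ is locally planar. Suppose that $z\in X_0$ has embedding dimension at least three. Then $\pi^{-1}(z)\subset Y_+$, and some $\eta\in N$ generates $\omega_X$ at $z$. Let $E\subset\bar N$ be the hyperplane of sections vanishing at $z$. Division by $\eta^2$ gives a map
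\[
\phi\colon\bar B_2\to\cO_{X_0,z}/\fm_z^2 .
\]
For $f\in\fa_z$, the form $f\eta$ is a section of $\omega_\cY$ near $\pi^{-1}(z)$. If it vanishes at all nodes over $z$, then its image in $\omega_{X_0}$ is the trace of a regular form on the normalization of $X_0'$. In that case $f\in\fm_z^2$ on $X_0$, by Lemma \ref{lem:conductor} below.

It follows that $\phi(F_2)=0$. It also follows that $\phi(\bar A_2)$ is the whole image of $\fa_z$. Indeed, local sections satisfy the residue conditions of Lemma \ref{lem:nodes} for the nodes over $z$, since the components imposing them lie in $\pi^{-1}(z)$. By Proposition \ref{prop:trace}(3), $\phi$ is therefore surjective. Thus $\codim F_2\ge4$, and $\codim F_1\ge1$ because $F_1$ vanishes at $z$. This contradicts Lemma \ref{lem:shrink}.

Since $N$ is saturated, $H^0(\omega_{X_0})=\bar N$ injects into the sections of $L(-\Sigma)$ on the reduced curve $\cY_0$. So $X_0$ is allowable. By Lemma \ref{lem:multiple}(3) and Proposition \ref{prop:U}, it remains to exclude a component $Y$ of multiplicity two with $Y^2<0$.

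Let $d=\deg L_X|_Y\ge1$, and let $E\subset\bar N$ consist of the sections vanishing on $Y$. We have $\pi^{-1}(Y)\subset Y_+$, and $E$ has codimension $r$ with $1\le r\le d+1$. For $Z=X_0-2Y$, Lemma \ref{lem:multiple}(2) gives $H^1(\omega_Z\otimes L_X(\Sigma))=0$. Hence the restriction maps
\[
\bar B_2=H^0(X_0,L_X^2)\longrightarrow H^0(2Y,L_X^2)\longrightarrow H^0(Y,L_X^2)
\]
are surjective. The composite kills $F_1$. The first map kills $F_2$, since elements of $\bar A^E$ are zero at the generic point of $Y$. Therefore
\[
\codim F_1+\codim F_2\ge(2d+1)+(4d+2-Y^2)\ge5(d+1),
\]
again contradicting Lemma \ref{lem:shrink}.
\end{proof}

It remains to justify the local fact invoked above.

\begin{lem}\label{lem:conductor}
Let $(O,\mathfrak n)$ be a complete Gorenstein curve singularity over $k$, possibly nonreduced, of embedding dimension at least three. Let $\eta$ generate $\omega_O$. If $f\eta$ is the trace of a regular form on a regular curve finite over $\Spec O$, then $f\in\mathfrak n^2$.
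\end{lem}

\begin{proof}
Choose $u\in\mathfrak n$ general, so that it generates the pullback of $\mathfrak n$ to the regular curve and to the normalization of $O_\red$. Then $O$ is free over $k[[u]]$, of rank $e$ say. The formula $\langle h\rangle\,du=\Tr(h\eta)$ defines a perfect pairing $(h,h')\mapsto\langle hh'\rangle$. For $h\in\mathfrak n^i$, both $\langle fh\rangle$ and the algebra trace $\operatorname{tr}(h)$ lie in $(u^i)$.

The Gorenstein ring $O/u$ has embedding dimension $r\ge2$, so its socle lies in $\mathfrak n^2$. Choose a basis $h_0=1,h_1,\dots,h_{e-1}$ of $O$ such that $h_j\in\mathfrak n$ for $1\le j\le r$, $h_j\in\mathfrak n^2$ for $j>r$, and $h_{e-1}$ lifts the socle. In the dual basis, $h_j^*\in\mathfrak n$ for $j\le r$, because $\langle h_j^*h_{e-1}\rangle=0$. Reducing the identity
\[
\sum_jh_jh_j^*=\sum_j\operatorname{tr}(h_j)h_j^*
\]
modulo $\mathfrak n^2$ gives $h_0^*\equiv e\,h_0^*$. So $h_0^*\in\mathfrak n^2$. Now every term of $f=\sum_j\langle fh_j\rangle h_j^*$ lies in $\mathfrak n^2$.
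\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:model}]
The set of saturated $N'\subset N^\sat$ with $\gamma(N')\le\gamma(N)$ is nonempty by \eqref{eq:sat}. Its members all contain the stable lattice. Along a decreasing chain the degrees therefore converge, so the norms converge uniformly to the norm of the intersection. This intersection is saturated. It belongs to the set, because $\varpi N'\subset N''\subset N'$ implies $\varpi^2B_2(N')\subset B_2(N'')\subset B_2(N')$, so that $\gamma$ is continuous. Zorn's lemma gives a minimal lattice, and we apply Propositions \ref{prop:trace}, \ref{prop:integral} and \ref{prop:planar}.
\end{proof}

\section{A valuative criterion for semistable curves}\label{sec:bounded}

Call a point $x\in P(\bK)$ \emph{bounded} if it lies over a smooth curve and $|f(x)|\le1$ for all $f\in\cO(P)$. We view sections of multiples of $\kappa-t\lambda$ as semi-invariant functions on $P$.

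\begin{thm}\label{thm:valuative}
Let $0<t<4$, and let $\sigma$ be a section of a positive multiple of $\kappa-t\lambda$. If $x\in P(\bK)$ is bounded and $|\sigma(x)|=1$, then $x\in P(R)$.
\end{thm}

\subsection{Lattices of a bounded point}

\begin{lem}\label{lem:extend}
Let a product $\Gamma$ of general linear groups, possibly infinite, act rationally on a $\Bbbk$-algebra $\mathcal B$. After enlarging $\bK$, every homomorphism $\mathcal B^\Gamma\to R$ extends to $\mathcal B$.
\end{lem}

\begin{proof}
The Reynolds operator gives an $R$-linear retraction of $\mathcal B'=\mathcal B\otimes_{\mathcal B^\Gamma}R$ onto $R$. So the completion of $\mathcal B'\otimes_R\bK$ for the gauge seminorm of $\mathcal B'$ is a nonzero Banach algebra. Its Berkovich spectrum is nonempty \cite[Theorem 1.2.1]{Ber}, and any point of it gives an extension.
\end{proof}

Let $x$ be a bounded point over $(C,\Sigma)$. Apply the lemma to the ring of functions on the bundle of frames of $\cH$ and all the $\cV_m$, which is affine over $P$. We obtain lattices $N\subset H$ and $\Lambda_m\subset V_m$ for all $m\ge1$, extending those given by $x$, for which \emph{every covariant is integral}. In particular, $N\subset\Lambda_1$ and $\Lambda_l\Lambda_m\subset\Lambda_{l+m}$.

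\begin{prop}\label{prop:lower}
We have $B_l(N)\subset\Lambda_l$ for all $l\ge1$.
\end{prop}

\begin{proof}
We must show that $A_l\subset\Lambda_l$. We use the following observation twice. Let $\mathcal F$ be a nef vector bundle and $\mathcal L$ an ample line bundle on a proper Deligne--Mumford stack with projective coarse space. For every $r\ge1$, the bundle $\cO_{\bP(\mathcal F)}(r)\otimes\mathcal L$ is ample. So there is $q\ge1$ such that, for any $R$-point and any linear functional $\ell$ on $\mathcal F_\bK$,
\begin{equation}\label{eq:nef}
|s(\ell)|=\|\ell\|^{rq}\quad\text{for some }s\in H^0(\Sym^{rq}\mathcal F\otimes\mathcal L^q).
\end{equation}
Let $(\cY,L)$ be the model attached to $N$ by Lemma \ref{lem:nodal}. Let $|\cdot|_L$ and $|\cdot|_\st$ be the metrics on $L_C$ defined by $L$ and by the stable model.

\smallskip
\emph{Step 1. For every $p\in C(\bK)$,}
\begin{equation}\label{eq:generate}
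\sup_m\ \sup_{\Theta\in\Lambda_m}|\Theta(p)|_L^{1/m}\ge1 .
\end{equation}
This is clear if $p$ specializes to $Y_+$, so assume that it does not. On the universal curve $\ocM_{4,n+1}$, the class $\psi_{n+1}$ is the relative log canonical bundle, and $\mathcal L=\psi_{n+1}+\kappa$ is ample. Here $\kappa$ is pulled back from $\ocM_{4,n}$.

Apply \eqref{eq:nef} with $\mathcal F=\psi_{n+1}$. The section $s$ is a covariant with values in $\cV_{(r+1)q}\otimes\kappa^q$. It gives $\Theta\in\Lambda_{(r+1)q}$ with $|\Theta(p)|_\st\ge c^{q}$, where $c>0$ depends only on the lattice in $\kappa$. Letting $r\to\infty$ proves \eqref{eq:generate} if $p$ retracts, on the skeleton of $\cY$, to a point of the stable skeleton. For then the two metrics agree at $p$.

Otherwise, identify the component of the complement of the stable skeleton containing $p$ with a disc $|z|<1$, where $z(p)=0$. The retraction of $p$ is the point of some radius $\rho<1$. At $p$ we have $|dz|_\st=1$ and $|dz|_L=\rho$. By Lemma \ref{lem:nodal}(3), some $\eta=\sum_j a_jz^{j-1}dz\in N$ has $|a_i|\rho^i\ge1$ for some $i$.

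Let $\mathcal F$ be the bundle on $\ocM_{4,n+1}$ with fiber $(\omega|_{ip_{n+1}})^\vee\otimes\psi_{n+1}^i$. It is an iterated extension of $\cO,\psi_{n+1},\dots,\psi_{n+1}^{i-1}$, so it is nef. It maps to $\cH^\vee\otimes\psi_{n+1}^i$, and $\eta$ defines a functional on it of norm at least $|a_i|$. The section in \eqref{eq:nef} induces a covariant
\[
\Sym^{rq}\cH\to\cV_{(ri+1)q}\otimes\kappa^q .
\]
Evaluating it on $\eta^{rq}$ gives $\Theta\in\Lambda_{(ri+1)q}$ with $|\Theta(p)|_\st\ge|a_i|^{rq}c^q$. Letting $r\to\infty$ again proves \eqref{eq:generate}.

\smallskip
\emph{Step 2. Passage to a cyclic cover.}
Step 1 applies after any extension of $\bK$, hence at every point of $C^{\rm an}$. Fix $\epsilon>0$. By compactness there is $m\ge l$ with $\max_{\Theta\in\Lambda_m}|\Theta|_L\ge e^{-\epsilon m}$ everywhere.

Take a nodal model $\cY_1\to\cY$ on which $\Lambda_m$ generates a line bundle, and take $\Theta\in\Lambda_m$ general. By Bertini, the divisor of $\Theta$ consists of disjoint sections which avoid the nodes and the marked points. So $|\Theta|_L\ge e^{-\epsilon m}$ on the skeleton of $\cY_1$.

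Let $\widetilde C\to C$ be the cyclic cover $\zeta^m=\Theta$, marked by the preimage of $\Sigma$. Each complementary disc of the skeleton contains at most one branch point, so the preimage of the skeleton is a skeleton of $\widetilde C$. For $\theta\in A_l$, the quotient $\theta/\zeta^{l-1}$ is a logarithmic $1$-form on $\widetilde C$, of norm at most $e^{\epsilon(l-1)}$ on this skeleton. Since $\epsilon$ is arbitrary, it suffices to prove:
\begin{equation}\label{eq:cover}
\text{if $\theta\in V_l$ and $\theta/\zeta^{l-1}$ lies in the stable lattice of $\widetilde C$, then $\theta\in\Lambda_l$.}
\end{equation}

\smallskip
\emph{Step 3. Proof of \eqref{eq:cover}.}
Let $Q\to\ocM_{4,n}$ be the bundle of lines in $\cV_m$. Let $Q^\circ$ be the open set where the curve is smooth and the section has simple zeros away from $\Sigma$. There is a normal projective variety $\widetilde Q\to Q$, surjective and finite over $Q^\circ$, on which $\cO(-1)$ has an $m$-th root $\mathcal T$ and the cyclic covers extend to a family of stable pointed curves. The pair $(\widetilde C,\zeta)$ gives a $\bK$-point of $\widetilde Q$ with a trivialization of $\mathcal T$.

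Let $\mathcal F$ be the eigenbundle of the logarithmic Hodge bundle containing the forms $\theta/\zeta^{l-1}$. It is nef. Multiplication by $\zeta^{l-1}$ defines a map
\[
\mathcal F\to\cV_l\otimes\mathcal T^{1-l}
\]
over $Q^\circ$. It is regular on $\widetilde Q$, because along every divisor both factors have K\"ahler norm at most one. Choose an ample $\mathcal L$ on $\widetilde Q$ and a map $\mathcal L\to\cO(a)\otimes\kappa^b$, with $a>0$, which is nonzero at our point. This is possible because $\widetilde Q$ is finite over $Q^\circ$.

For $r$ divisible by $m$, a section $s$ as in \eqref{eq:nef} gives a section of $\Sym^{rq}\cV_l\otimes\cO(e)\otimes\kappa^{bq}$ on $\widetilde Q$, for some $e>0$. The coefficients of its characteristic polynomial over $Q$ are covariants
\[
\Sym^{ei}\cV_m\to\Sym^{rqi}\cV_l\otimes\kappa^{bqi}.
\]
They take integral values on $\Theta$. Hence the value of $s$ at $(C,\Theta)$ is integral too.

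Now let $\ell\in\Lambda_l^\vee$, and view it as a functional on $\mathcal F_\bK$. We have shown that $|s(\ell)|\le c_1^q$, with $c_1$ independent of $r$, $q$ and $s$. By \eqref{eq:nef}, $\|\ell\|\le c_1^{1/r}$ for all such $r$. So $\|\ell\|\le1$, which is \eqref{eq:cover}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:valuative}}
Put $\lambda(x)=\deg N$ and $\kappa(x)=\deg\Lambda_2-\deg N$. The isomorphisms \eqref{eq:mumford} and their inverses are covariants, so $\deg\Lambda_m=\lambda(x)+\binom m2\kappa(x)$.

Let $N'$ and $X$ be given by Theorem \ref{thm:model}, and define $\lambda(X)$ and $\kappa(X)$ in the same way. By Proposition \ref{prop:lower},
\begin{equation}\label{eq:first}
\kappa(X)-4\lambda(X)=\gamma(N')\le\gamma(N)\le\kappa(x)-4\lambda(x).
\end{equation}
Let $S_m=\{\theta\in V_m:\log\|\theta\|\le mD\}$, with $D$ attached to $N$. Choose $c\in\bK$ with $\log|c|=\max D$. Then $B_m(N')\subset S_m\subset cA_m\subset c\Lambda_m$. Comparing the quadratic terms of the degrees gives
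\begin{equation}\label{eq:second}
\kappa(X)\le\kappa(x).
\end{equation}

We claim that \eqref{eq:second} is strict if there is some $\eta\in N^\sat\setminus N'$. Let $X'$ be the normal model attached to $N'$ in Proposition \ref{prop:trace}, and $L'$ its ample line bundle. Since $N'$ is saturated, $\eta$ has norm $e^a>1$ with respect to $L'$ along a component $Z$ of $X_0'$. Let $\theta$ run through lifts to $H^0(X',L'^m)$ of a basis of $H^0(Z,L'^m)$, for $m\gg0$. The sections $\eta^m\theta$ lie in $S_{2m}$, and show that
\[
\deg S_{2m}-\deg B_{2m}(N')\ge am\,h^0(Z,L'^m).
\]
The right side grows quadratically, which proves the claim.

Finally, $\sigma$ is integral on $X$ and is a unit at $x$. So $\kappa(X)-t\lambda(X)\ge\kappa(x)-t\lambda(x)$. By \eqref{eq:convex}, both \eqref{eq:first} and \eqref{eq:second} are equalities. Hence $N'=N^\sat$ and $\deg N'=\deg N$, so $N'=N$. The inclusions $H^0(L_X^m)=B_m(N)\subset\Lambda_m$ are then equalities, by degree. Thus $x$ is a frame of the model $X$. \qed

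\section{Existence of good moduli spaces}\label{sec:gms}

The pair $(\ocM_{4,n},\alpha\delta)$ is klt for $\alpha<1$, and $\psi$ is nef and big. By \cite[Corollary 1.1.9]{BCHM}, applied on the coarse space, the ring
\begin{equation}\label{eq:ring}
\bigoplus_{a,b\ge0}H^0\big(\ocM_{4,n},\lfloor a\fL_0+b\fL_{9/10}\rfloor\big)
\end{equation}
is finitely generated. For $\alpha>\frac9{11}$ the divisor $\fL_\alpha$ is ample \cite{ACG}. So $\oM_{4,n}(\alpha)$ is a normal projective variety whenever $\fL_\alpha$ is big.

\begin{thm}\label{thm:gms}
If $0<t<4$ and $\fL_\alpha$ is big, then $\ocM_{4,n}(\alpha)\to\oM_{4,n}(\alpha)$ is a good moduli space.
\end{thm}

Fix a nonzero section $\sigma$ of a multiple of $\fL_\alpha$. Let $P_\sigma\subset P$, $\cX\subset\cU$ and $M\subset\oM_{4,n}(\alpha)$ be its nonvanishing loci, so that $M=\Spec\cO(P_\sigma)^G$. We must show that $\cX\to M$ is a good moduli space.

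By bigness, there is a section $h$, divisible by $\sigma$, whose nonvanishing locus $U\subset\ocM_{4,n}$ is affine and consists of smooth curves without automorphisms. The affine variety $P|_U$ has complement of codimension at least two in $P_h$, so it equals $P_h$. Thus $U$ is open in $M$, and $\cX\to M$ is an isomorphism over $U$.

An \emph{arc} in a variety over $M$ means a $\Bbbk[[\varpi]]$-point whose generic point lies over $U$. We allow finite extensions of $\Bbbk[[\varpi]]$, and write $v$ for the valuation.

\subsection{Two consequences of the valuative criterion}

\begin{lem}\label{lem:S}
The stack $\cX$ is S-complete.
\end{lem}

\begin{proof}
Let $O$ be a DVR with uniformizer $\varpi$. By the Cartan decomposition, a map $\ST_O\setminus0\to\cX$ is given by points $x,x'\in P_\sigma(O)$ and a cocharacter $\rho$ of $G$ with $x'=\rho(\varpi)x$. It extends to $[\Spec\cO(P_\sigma)/G]$ by normality. The origin maps to the specialization of $x''=\rho(\sqrt\varpi)x$, and we must show that this lies in $P_\sigma$.

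We may assume that $O$ is complete. Being an integral point of $P_\sigma$ is an open and closed condition in the valuation topology. Since $P$ is smooth, we may therefore perturb $x$ and assume that the generic curve is smooth. Every $\rho$-eigenfunction $f\in\cO(P)$ satisfies $|f(x'')|^2=|f(x)f(x')|$. So $x''$ is bounded and $|\sigma(x'')|=1$, and Theorem \ref{thm:valuative} applies. The extension is unique because the diagonal is affine.
\end{proof}

\begin{lem}\label{lem:closed}
Let $W\to M$ be \'etale, with $W$ affine and irreducible. Let $\cZ\subset\cX_W=\cX\times_MW$ be an integral closed substack with ideal $\mathcal I$, and let $o\in W(\Bbbk)$ lie in the closure of its image. There is $c>0$ such that every arc through $o$ lifts, over some valued field extension, to a point of $\cX_W(R)$ with $v(\mathcal I)\ge c\,v(\fm_o)$.

In particular, $\cX_W\to W$ is closed and surjective.
\end{lem}

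\begin{proof}
Put $P_W=P_\sigma\times_MW$. If $\mathcal I\ne0$, the order of vanishing along the preimage of $\cZ$ in $P_W$ restricts to a valuation $w$ of $\Bbbk(W)$. It is trivial or divisorial, and its center contains $o$. In the latter case $w$ is bounded above on $\cO_{W,o}$ by a divisorial valuation centered at $o$. Izumi's theorem \cite{Rees} bounds any such valuation by a multiple of the $\fm_o$-adic order. So there is $c>0$ with $\ord_of\ge cj$ for all $f\in\cO(W)$ which pull back into $\mathcal I^j$. This is also true if $\mathcal I=0$.

Let $\mathcal B=\bigoplus_jH^0(P_W,\mathcal I^j)T^j$, and choose $a\in R$ with $v(a)=c\,v(\fm_o)$. The arc and the substitution $T\mapsto a^{-1}$ define a homomorphism $\mathcal B^G\to R$. Extend it to $\mathcal B$ by Lemma \ref{lem:extend}.

Since $P_W|_U$ is a principal affine open subset of $\Spec\cO(P_W)$, we obtain a $\bK$-point of $P_W$. Its image in $P$ is bounded, and $\sigma$ is a unit there. By Theorem \ref{thm:valuative} it is an $R$-point. Global sections of $\mathcal I$ have valuation at least $v(a)$ on it, and they generate $\mathcal I$ because $P_W$ is quasi-affine.
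\end{proof}

\subsection{Proof of Theorem \ref{thm:gms}}
Fix $\mu\in M(\Bbbk)$. By Lemma \ref{lem:closed}, there is a closed point $y\in\cX$ over $\mu$. By Lemma \ref{lem:S}, (G1) and (G2), it has an irreducible affine \'etale neighborhood
\[
f\colon(\cW,w)=([\Spec A/G_y],w)\to(\cX,y).
\]
Let $W=\Spec A^{G_y}$, and let $o\in W$ be the image of $w$. Over $U$ we have $\cW_U=W_U$, which is \'etale over $U$.

Apply Lemma \ref{lem:closed} on $M$ with $\cZ=\{y\}$, and lift along $f$. We find that every arc through $\mu$ lifts to $W$ through $o$, with
\begin{equation}\label{eq:izumi}
v(\fm_o)\ge c\,v(\fm_\mu).
\end{equation}
The lift is defined over a finite extension, since $W_U\to U$ is \'etale.

We claim that $y$ is the only closed point over $\mu$, and that the lift is unique. Take two lifts of one arc, in the charts of closed points $y$ and $y'$. By semistable reduction for affine quotients, after a finite extension they lift to the quotient stacks with closed special points. The resulting two families in $\cX$ have the same generic fiber. So they extend to a map $\ST\to\cX$. The origin maps to a common specialization of $y$ and $y'$, and hence $y=y'$.

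Now use the same chart for both lifts. Since $f$ is \'etale and preserves the stabilizer at $w$, the map $\ST\to\cX$ lifts to $\cW$ by (G3). The residual gerbe of $w$ is open in the preimage of that of $y$. So both special points of $\ST\setminus0$ map to $w$, and the lift restricts to the two given families in $\cW$. The composite $\ST\to W$ factors through the spectrum of the DVR. So the two arcs in $W$ coincide, which proves the claim.

Consequently \eqref{eq:izumi} holds for \emph{every} arc through $o$. It follows that $o$ is isolated in its fiber over $M$. Otherwise, approximating a curve in that fiber by arcs would make $v(\fm_\mu)/v(\fm_o)$ unbounded. So $\widehat\cO_{M,\mu}\to\widehat\cO_{W,o}$ is a finite extension of normal domains. It has degree one, by uniqueness of lifts. After shrinking, $W\to M$ is therefore \'etale.

The map $\cW\to\cX_W$ is then affine, \'etale and birational, so it is an open immersion. Its image contains the unique closed point over $o$, and hence the whole fiber. By Lemma \ref{lem:closed}, it is an isomorphism over a neighborhood of $o$. Being a good moduli space is \'etale local on the target \cite{Alp}, and the theorem follows. \qed

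\section{The models and the wall at \texorpdfstring{$\alpha=3/8$}{alpha=3/8}}

\subsection{Proof of Theorem \ref{thm:main}}
If $\alpha>\frac9{11}$, the nonvanishing locus of a section $\sigma$ in $\ocM_{4,n}$ has affine coarse space. Its frame bundle is affine and has complement of codimension at least two in $P_\sigma$, so it equals $P_\sigma$. Hence $\ocM_{4,n}(\alpha)=\ocM_{4,n}$. For $\frac38<\alpha\le\frac9{11}$ we have $1\le t<4$, and (1) follows from Theorem \ref{thm:gms}.

Choose homogeneous generators of the ring \eqref{eq:ring}. Each is a section of a multiple of some $\fL_{\alpha_i}$. For $\alpha\le\frac9{10}$, a curve is $\alpha$-semistable exactly when $\alpha$ lies in the closed interval spanned by those $\alpha_i$ whose generator does not vanish at it. This gives finiteness and the open immersions in (2). The lower row comes from the universal property of good moduli spaces.

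For (3), suppose that the stabilizer of every closed point of $\ocM_{4,n}(\alpha_c)$ acts on $\lambda$ through a finite group. Then a power of $\lambda$ descends to $\oM_{4,n}(\alpha_c)$ \cite[Theorem 10.3]{Alp}. For $\alpha$ near $\alpha_c$, the divisor $\fL_\alpha$ then descends to an ample divisor. So $\ocM_{4,n}(\alpha_c)\subset\ocM_{4,n}(\alpha)$, and $\alpha_c$ is not critical. Thus some stabilizer has a one-parameter subgroup with $\chi_\lambda\ne0$. It acts trivially on $\fL_{\alpha_c}$. \qed

\subsection{The big range}
Let $\kappa^{(j)}$ be the pullback of $\kappa$ from $\ocM_{4,j}$ to $\ocM_{4,n}$. Let $\omega_i$ be the pullback of $\psi$ under the map to $\ocM_{4,1}$ which remembers $p_i$. Then $\kappa-\kappa^{(j)}$ is nef, $\kappa-\kappa^{(0)}-\sum\omega_i$ is an effective sum of divisors of curves with rational tails, and $\sum\omega_i$ is big.

The maximal minors of the multiplication map $\Sym^2H^0(\omega)\to H^0(\omega^2)$ define a section
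\[
q\in H^0\big(\Sym^2\cH\otimes\cO(\kappa^{(0)}-4\lambda)\big).
\]
At a canonical $(2,3)$ complete intersection, it is an equation of the quadric. Its polar form gives sections $q(p_i,p_j)$ of $\kappa^{(0)}-4\lambda+\omega_i+\omega_j$. At such a curve, $q(p_i,p_j)$ is nonzero unless the line through $p_i$ and $p_j$ lies on the quadric.

Let $Y\to\bP^1$ be a general pencil of $(3,3)$ curves on $\bP^1\times\bP^1$, with exceptional sections $E_1,\dots,E_{18}$. Let $h$ be the class of bidegree $(1,1)$, and $F=3h-\sum E_i$ the fiber class. Then $K_{Y/\bP^1}=h+F$. Marking $E_1$ and $E_2$ gives a curve in $\ocM_{4,2}$ with
\begin{equation}\label{eq:pencil}
\kappa=(h+F+E_1+E_2)^2=16,\qquad\lambda=4 .
\end{equation}

\begin{prop}\label{prop:big}
Let $t\ge0$. For $n=1$, the divisor $\kappa-t\lambda$ is big if and only if $t<\frac{29}8$. For $n=2$, it is big if and only if $t<4$. For $n\ge3$, it is big for all $t\le4$.
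\end{prop}

\begin{proof}
For $n\ge2$, the product of the $q(p_i,p_j)$ shows that $\kappa-4\lambda-(1-\frac2n)\sum\omega_i$ is effective. Since $\kappa$ is ample, this gives the asserted bigness. For $n=2$, the pencils \eqref{eq:pencil} cover a dense subset of $\oM_{4,2}$, so $\kappa-t\lambda$ is not big for $t\ge4$.

Let $n=1$. The discriminant of $q$ is a nonzero section of $4\kappa^{(0)}-14\lambda$. The function $p\mapsto q(p_1,p)$ vanishes to order two at $p_1$, and its leading coefficient is a nonzero section of $\kappa^{(0)}-4\lambda+4\psi$. Hence
\[
16\kappa-58\lambda=3(4\kappa^{(0)}-14\lambda)+4(\kappa^{(0)}-4\lambda+4\psi)
\]
is effective.

Conversely, write a general pointed curve on $\bP^1\times\bP^1$ as $f=u+v+\cdots=0$, marked at the origin. Rescaling $u$ and $v$ by $\varpi$ degenerates it to the union of a conic and two double rulings, a curve which also appears in \cite{Jen13}. This curve lies in $\cU$ by Proposition \ref{prop:U}. The forms $\{1,u,v,uv\}\,du/f_v$ have weights $1,2,2,3$, so this model has $\lambda=8$. The nine holomorphic quadratic differentials have total weight $36$, and the polar parts at the marked point add $1$. So $\kappa=37-8=29$. A nonzero section of a multiple of $\kappa-t\lambda$ is integral on this model, which forces $29-8t\ge0$.
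\end{proof}

\subsection{Proof of Theorem \ref{thm:sharp}}
The values $t=\frac{29}8$ and $t=4$ correspond to $\alpha=\frac{30}{67}$ and $\alpha=\frac38$. So Proposition \ref{prop:big} gives (1) and the first assertion of (2).

Let $n\ge3$. In the pencil $Y$, keep $E_1$ as the first marked point, and attach along $E_2$ a fixed smooth rational curve carrying $p_2,\dots,p_n$. We obtain $\beta\colon\bP^1\to\ocM_{4,n}$, still with the degrees \eqref{eq:pencil}. For $0<t<4$, write
\[
\kappa-t\lambda=\tfrac t4(\kappa^{(2)}-4\lambda)+\Big(\tfrac t4(\kappa-\kappa^{(2)})+\big(1-\tfrac t4\big)\kappa\Big).
\]
The second summand is ample, and the section of $\kappa^{(2)}-4\lambda$ induced by $q(p_1,p_2)$ does not vanish along $\beta$. So $\beta$ maps into $\ocM_{4,n}(\frac38+\epsilon)$. By finite generation of \eqref{eq:ring}, this stack is contained in the $\frac38$-semistable locus, and so it maps to $\oM_{4,n}(\frac38)$. By \eqref{eq:pencil}, this map contracts $\beta$.

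Suppose that $\cX$ exists. Then $\beta$ lands in a fiber of its good moduli space. By (G2), this fiber has the form $[\Spec A/\mathrm{GL}_r]$. Vector bundles and their sections extend over the origin of $\bA^2$. Hence the composite $\bA^2\setminus0\to\bP^1\to\cX$ extends to a flat family $Z\to\bA^2$ of pointed Gorenstein curves, with $L_Z$ an ample line bundle.

For $m\gg0$, the direct image of $L_Z^m$ is locally free. It is therefore the unique extension of the pullback of $\beta^*\cV_m=\bigoplus_i\cO(a_{m,i})$. So the scaling action of $\bG_m$ lifts to $(Z,L_Z)$, and its weights on $H^0(Z_0,L_Z^m)$ are the $a_{m,i}$, up to a common sign. The limit
\[
\lim_{m\to\infty}\tfrac1m\max_ia_{m,i}
\]
is then the weight of $L_Z$ at a fixed point of $Z_0$, up to sign. In particular, it is an integer.

On the other hand, let $a\ge m$. A section of $\beta^*\cV_m(-a)$ vanishes on the constant rational tail. It is therefore a section on $Y$ of
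\[
m(h+F+E_1+E_2)-aF-E_2=(4m-3a)h+(a-m)\textstyle\sum E_i+mE_1+(m-1)E_2 .
\]
This class is effective if and only if $3a\le4m$. So the limit equals $\frac43$, a contradiction. This proves (2). The last assertion of the theorem follows from (1), (2) and, for $n=0$, from \cite{ADLW}. \qed

\end{document}
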